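\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}
\newcommand{\T}{\mathbb T}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}\newcommand{\cN}{\mathcal N}\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}\newcommand{\cJ}{\mathcal J}\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}\newcommand{\mes}{\operatorname{mes}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Sharp $\frac12$-H\"older regularity of the Lyapunov exponent for analytic quasi-periodic Schr\"odinger cocycles at almost every frequency}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

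\begin{abstract}
Fix any real analytic potential on the circle. We prove that for almost every frequency, the Lyapunov exponent and the integrated density of states are locally $\frac12$-H\"older wherever the Lyapunov exponent is positive. The exponent is optimal, and does not depend on the potential, the coupling or the acceleration $\kappa$. The best exponents previously known were those below $1/(2\kappa)$, a threshold that cannot be raised when the frequency is prescribed.
\end{abstract}

\section{Introduction and the Main Results}

Let $v$ be a real analytic function on $\T=\R/\Z$. For a phase $x\in\T$ and an irrational frequency $\omega$, define an operator on $\ell^2(\Z)$ by
\begin{equation}
(H(x)\varphi)(n)=\varphi(n+1)+\varphi(n-1)+v(x+n\omega)\varphi(n).
\end{equation}
Its transfer matrices at energy $E$ are
\[
M_{[a,b]}(x)=\prod_{j=b}^{a}\begin{pmatrix}E-v(x+j\omega)&-1\\1&0\end{pmatrix},\qquad M_n=M_{[1,n]}.
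\]
For small $|y|$ put
\[
L(\omega,E;y)=\lim_{n\to\infty}\frac1n\int_\T\log\|M_n(x+iy)\|\,dx .
\]
The \emph{Lyapunov exponent} is $L(E)=L(\omega,E;0)$. The \emph{acceleration} $\kappa(E)$ is the right derivative of $L(\omega,E;y)/2\pi$ at $y=0$; it is an integer \cite{A1}. The \emph{integrated density of states} $\cN$ is related to $L$ by the Thouless formula $L(E)=\int\log|E-E'|\,d\cN(E')$.

Goldstein and Schlag \cite{GS1} showed that for almost every $\omega$, both functions are H\"older continuous where $L>0$. The size of the exponent has been studied ever since. Bourgain \cite{B2} made it independent of the lower bound on $L$. Han and Zhang \cite{HZ}, whose paper is our starting point, made it independent of the coupling constant at large coupling, and covered some Liouville frequencies. They also noted that a sharp exponent was missing for general analytic potentials. The exponent $\frac12$ was known for Diophantine $\omega$ at small coupling, and for the non-critical almost Mathieu operator \cite{AJ1} (see also \cite{B1}).

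For trigonometric polynomials of degree $k$, every exponent below $1/(2k)$ was obtained in \cite{GS2}. You \cite{Y} conjectured that the degree can be replaced by the acceleration. Han and Schlag \cite{HS1,HS2} proved this for every exponent below $1/(2\kappa)$. Ge and Jitomirskaya \cite{GJ} reached $\frac12$ for type I operators, which includes the case $\kappa=1$. Related perturbative results are in \cite{GYZ,CSZ}. Most recently, Ye and You \cite{YY} showed that $1/(2\kappa)$ is sharp: for every Diophantine $\omega$ and every $\kappa$, some potential has exactly this local exponent.

The potentials in \cite{YY} are tuned to the frequency. We show that if the potential is fixed first, then at a typical frequency the acceleration plays no role.

\begin{thm}\label{main}
Let $v$ be real analytic. For Lebesgue almost every $\omega$, and every compact interval on which $L(\omega,\cdot\,;0)>0$, there is a constant $C$ such that
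\[
|L(E)-L(E')|+|\cN(E)-\cN(E')|\le C|E-E'|^{1/2}
\]
for all $E,E'$ in that interval.
\end{thm}

\begin{rmk}\label{opt}
The modulus is optimal. For every $v$ and every irrational $\omega$, the increment of $\cN$ at the top of the spectrum is not $o(|E-E'|^{1/2})$; see the Appendix.
\end{rmk}

\begin{rmk}
By \cite{YY}, no Diophantine condition can replace ``almost every'', and the exceptional set must depend on $v$. Our proof does not describe that set, and the constant $C$ is not effective.
\end{rmk}

\begin{cor}\label{cor}
(a) Let $f$ be non-constant and real analytic. For each $\lambda>\lambda_0(f)$ and almost every $\omega$, the functions $L$ and $\cN$ of the potential $\lambda f$ are $\frac12$-H\"older on $\R$.

(b) For any real analytic $v$ and almost every $\omega$, they are $\frac12$-H\"older near every energy that is not critical in the sense of \cite{A1}.
\end{cor}

Here is the idea of the proof. If the bound fails, some eigenvalue is flatter than a parabola as a function of the phase. Such flatness has two possible sources. One is a degenerate critical point that persists at all scales. The other is a resonance of at least three eigenvalue branches whose slopes have both signs. Triple resonances at very different distances were eliminated in \cite{GS3}. At comparable distances, however, they can survive a change of $\omega$, namely when the three inverse branches satisfy a linear relation.

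So we must rule out two identities, and we cannot perturb $v$ to do it. We use the fact that each resonance gives the eigenvalue branches a pole with an exponentially small coefficient. An identity valid on a set of positive measure continues up to these poles, and we show that their leading terms cannot cancel. A Remez-type inequality then makes the absence of linear relations quantitative.

Several tools are borrowed. The removal of frequencies follows Bourgain and Goldstein \cite{BG}. Counting zeros of determinants and following them from scale to scale comes from \cite{GS2,HS1}. Bounding the number of singular regions and then choosing a scale by pigeonhole is also done in \cite{HSY}. The continuation argument is modelled on the classical quasi-analyticity of series $\sum a_j/(z-z_j)$ with rapidly decaying $a_j$.

Section 2 states the technical lemmas, and Section 3 uses them to eliminate triple resonances. The lemmas are proved in Section 4, and the main results in Section 5.

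\section{Useful lemmas}

We write $\|\cdot\|$ also for the distance to $\Z$, and $D(z,r)$ for a disc. The constants $c,C>0$ may change from line to line.

\subsection{Large deviations and Green's functions}

For an interval $\Lambda\subset\Z$ let $H_\Lambda$ be the Dirichlet restriction, $f_\Lambda=\det(E-H_\Lambda)$, $G_\Lambda=(E-H_\Lambda)^{-1}$ and $f_n=f_{[1,n]}$. Let $\mathcal D$ be the set of $\omega$ with $\|m\omega\|\ge c_0m^{-1}(1+\log m)^{-2}$ for all $m\ge1$. As $c_0\to0$ these sets exhaust almost all frequencies.

Fix $(\omega_0,E_0)\in\mathcal D\times\R$ with $\gamma=L(\omega_0,E_0;0)>0$, and put $\epsilon=\gamma/1000$. There are $h>0$, $0<\sigma<\frac1{10}$, a neighborhood $\Omega$ of $\omega_0$ in $\mathcal D$, and a complex disc $U$ centered at $E_0$ with the following properties. They hold uniformly for $\omega\in\Omega$, $E\in U$, $|y|\le3h$ and large $n$.
\begin{itemize}
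\item[(L1)] $L=L(\omega,E;y)$ satisfies $|L-\gamma|\le\epsilon$. It is convex and Lipschitz in $y$, and H\"older in $E$.
\item[(L2)] $\log\|M_n(x+iy)\|\le nL+n^{1-\sigma}$ for all $x\in\T$.
\item[(L3)] $\log|f_n(x+iy)|\ge nL-n^{1-\sigma}$ on average over $x$, and also pointwise outside a set of measure $e^{-n^\sigma}$.
\item[(L4)] The cocycle is uniformly hyperbolic for $h/2\le|y|\le2h$, and $f_n$ has no zeros on $|y|=h$.
\end{itemize}
For (L1) see \cite{BJ,JKS,GS1}. Properties (L2) and (L3) are \cite[Proposition 4.3, Lemma 2.10, Proposition 2.11]{GS2} combined with \cite[Theorem 5.1]{GS1}. Those proofs do not require $E-v(\cdot+iy)$ to be real; compare \cite[\S2.3]{HS1} and \cite[\S2.3]{HSY}.

For (L4), the function $L(\omega_0,E_0;y)$ is affine and positive on each side of $y=0$. By \cite{A1} the cocycle is uniformly hyperbolic there, with holomorphic invariant directions. Neither direction is identically a coordinate axis, so we can choose $h$ such that both avoid the axes on $|y|=h$. These conditions are open in $(\omega,E)$, and they give (L4).

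Let $I\subset U$ be a compact real interval centered at $E_0$, and $I'$ its middle half. By a countable covering, it suffices to prove the bound on $\cN$ in $I'$ for almost every $\omega\in\Omega$.

Call a site $i$ \emph{$k$-singular} for the phase $z$ if $|f_{[i-k,i+k]}(z)|\le e^{2k(\gamma-4\epsilon)}$, and \emph{regular} otherwise. At a regular site, Cramer's rule and (L2) give
\begin{equation}\label{reg}
|G_{[i-k,i+k]}(j,j')|\le Ce^{12\epsilon k-\gamma|j-j'|}.
\end{equation}
This survives perturbations of the diagonal of size $e^{-C_0k}$. We use three standard facts.
\begin{itemize}
\item[(S1)] By Jensen's formula and Cartan's estimate, $f_n$ has at most $Cn$ zeros in $|y|\le\frac52h$, and at most $Cn^{1-\sigma}$ in a disc of radius $1/n$. The set of $z$ with $|\Im z|\le2h$ and $|f_{[-k,k]}(z)|\le e^{2k(\gamma-2\epsilon)}$ lies in $Ck$ discs of radius $e^{-ck^\sigma}$. It contains every phase for which $0$ is $k$-singular at some energy within $e^{-C_0k}$ of $E$.
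\item[(S2)] If $\phi(i)=1$, $|\phi|\le2$ and $|(H-E)\phi|\le e^{-C_0k}$ on $[i-k,i+k]$, then $i$ is $k$-singular.
\item[(S3)] Suppose each $i\in\Lambda$ lies in an interval $\Lambda_i\subset\Lambda$ of length at most $w$ with $\|G_{\Lambda_i}\|\le B$. Suppose also that $|G_{\Lambda_i}(i,j)|\le\frac14e^{-c(|i-j|+1)}$ for each endpoint $j$ of $\Lambda_i$ that is not an endpoint of $\Lambda$. Then the resolvent identity gives $|G_\Lambda(i,j)|\le2Be^{-c(|i-j|-w)_+}$.
\end{itemize}

\subsection{Removing frequencies}

At a scale $\ell$ we may replace $v$ on $[-3\ell,3\ell]$ by a polynomial of degree $\ell^C$, with error $e^{-\ell^2}$ in a complex neighborhood. The sets below are then semi-algebraic in a bounded number of variables. Singular sets are replaced by semi-algebraic sets lying between the two thresholds above. Quantifier elimination, cell decomposition and the choice of sections cost only a power of the degree \cite[Chapter 9]{B2}.

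The scale $N$ always runs over powers of $2$. So a statement holds for almost every $\omega$ and all large $N$ as soon as it fails on a set of measure $O((\log N)^{-2})$.

\begin{lm}\label{elim}
Let $Y\subset[0,1]\times[-5,5]$ be semi-algebraic of degree at most $B$, with fibers $Y_\omega$. For $m_1\le|m|\le10N$, let $I_m$ be a union of at most $B$ intervals. Consider the set of $\omega$ such that $\mes Y_\omega\le\beta$ and, for some such $m$, both $\omega\in I_m$ and $m\omega\in Y_\omega+\Z$. Its measure is at most
\[
B^C\Big(\frac1{m_1}+\beta\sum_m\big(\mes I_m+|m|^{-1}\big)\Big).
\]
\end{lm}

Fix $0<\theta\le\sigma^2/100$ with $10C_1\theta<1$, where $C_1$ is the absolute constant of Lemma \ref{speeds}. Call $(\omega,E)$ \emph{$N$-nonresonant} if there is a $k\in[\log N,N^\theta]$ such that no phase with $|\Im z|\le2h$ has two $k$-singular sites at a distance in $[N^\theta,10N]$. Let $\cG(n_0)$ be the set of $E\in U$ that are $N$-nonresonant for all $N\ge n_0$. Call $E$ \emph{tame} if it lies in some $\cG(n_0)$.

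\begin{lm}\label{tame}
For almost every $\omega$ and large $n_0$, the area of $U\setminus\cG(n_0)$ and the length of $I\setminus\cG(n_0)$ are at most $e^{-n_0^c}$.
\end{lm}

To each $N$ we attach the following scales, rounded up to powers of $2$:
\[
\ell_*=(\log N)^2,\qquad \ell_0=(\log N)^{A_0},\qquad \ell_{j+1}=\ell_j^+\ \ (j<j_{\max}),\qquad\text{where } \ell^+=e^{(\log\ell)^{A_0}}.
\]
Here $A_0$ and $j_{\max}$ are large constants, so all these scales are $N^{o(1)}$. For each scale $\ell$ put $S=\ell^{1/4}$ and $T=\ell^{1/2}$.

An \emph{$\ell$-branch} at energy $E\in I$ and phase $z\in[-1,2]$ is an eigenvalue $\lambda(x,\omega)$ of some $H_\Lambda(x)$, with $[-\ell,\ell]\subset\Lambda\subset[-2\ell,2\ell]$, such that at $x=z$:
\begin{itemize}
\item $\lambda=E$, and no other eigenvalue is within $e^{-S}$ of $E$;
\item the eigenvector attains its largest modulus in $[-\ell/2,\ell/2]$.
\end{itemize}
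We use the polynomial potential in this definition. That changes $\lambda$ and its first derivatives of any fixed order by $O(e^{-\ell^2/2})$.

If $\lambda_x\ne0$, we solve $\lambda=E$ for $z=z(E,\omega)$. The \emph{speed} of the branch is $s=z_E$, and $s'=z_{EE}$. For three branches put
\begin{equation}\label{W}
W=\det\,(1,s_i,s_i')_{i=1,2,3}.
\end{equation}
In the next two lemmas $u$ and $w$ are differences of two functions $z(E,\omega)$. All branches are taken at the same energy and at one of the above scales.

\begin{lm}\label{speeds}
For almost every $\omega$ and large $N$, if $\|u-m\omega\|\le N^{-3}$ with $\ell^{C_1}\le|m|\le10N$, then $|u_E|>N^{-3}$.
\end{lm}

\begin{lm}\label{tang}
Fix numbers $\varepsilon=\varepsilon(N,\ell)<1$. For almost every $\omega$ and large $N$ the following holds. If $\|u-m\omega\|\le\varepsilon$ and $\|w-m'\omega\|\le\varepsilon$ with $|m|,|m'|\le10N$, then there are real numbers $E',E''$ such that
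\[
|u_EE'+u_\omega-m|+|u_{EE}E'^2+2u_{E\omega}E'+u_{\omega\omega}+u_EE''|\le N^{C_2}\varepsilon^{1/3}.
\]
The same inequality holds for $(w,m')$ with the same $E',E''$. The constant $C_2$ is absolute.
\end{lm}

\subsection{Eigenphases at tame energies}

For $\Lambda=[a,b]\ni0$ put $F^\Lambda=f_\Lambda/(f_{[a,-1]}f_{[1,b]})=1/G_\Lambda(0,0)$. Define $\Psi^\Lambda$ by
\[
\Psi^\Lambda(0)=1,\qquad(E-H_\Lambda)\Psi^\Lambda=F^\Lambda\delta_0 .
\]
Put $d_n=n^{\sigma/10}$ and $\rho_n=e^{-n^{3\theta}}$. At scale $n$, call $\Lambda$ \emph{admissible} if $d_n\le-a,b\le9n$. A phase $x$ is a \emph{$d$-center} if there is a $\phi$ with $\phi(0)=1$, $|\phi|\le2$, and $|(H(x)-E)\phi|\le e^{-d}$ on $[-d,d]$.

\begin{lm}\label{local}
Let $(\omega,E)$ be $n$-nonresonant with $n$ large. Let $x$ be a $d$-center, with $d_n\le d\le n$ and $|\Im x|\le\frac32h$. Let $\Lambda$ be admissible and $d'\ge d_n$.

(a) On the complex polydisc of radius $\rho_n$ about $(x,E,\omega)$,
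\[
|G_{\Lambda\setminus\{0\}}(i,j)|\le e^{Cn^{2\theta}-\gamma|i-j|/2}.
\]
Changing $\Lambda$ outside $[-d',d']$ changes $F^\Lambda$ and $\Psi^\Lambda$ by at most $e^{-cd'}$.

(b) $F^\Lambda(\cdot,E,\omega)$ has at most $C$ zeros in $D(x,\rho_n/2)$, and one of them is within $e^{-cd}$ of $x$. Changing $\Lambda$ outside $[-d',d']$ moves the zeros in $D(x,\rho_n/4)$ by at most $e^{-cd'}$.
\end{lm}

An \emph{eigenphase} is a $z$ with $|\Im z|\le h$ for which $H(z)\psi=E\psi$ has a nonzero solution in $\ell^2$. It is \emph{centered} if $\psi$ can be normalized so that $\psi(0)=1$ and $|\psi|\le2$. An orbit $z+\Z\omega$ of eigenphases is a \emph{sheet}. We represent a sheet $b$ by a phase $z_b$ for which $|\psi|$ is largest at $0$.

\begin{lm}\label{sheets}
Let $E\in\cG(n_0)$ with $n_0$ large.

(a) At a centered eigenphase, the Taylor series of $F^{[-n,n]}$ and $\Psi^{[-n,n]}$ in $(x,E,\omega)$ converge coefficientwise as $n\to\infty$. The limits are formal series $F,\Psi$ with $(E-H)\Psi=F\delta_0$ and $|\partial^\alpha\Psi(i)|\le e^{C_\alpha n_0-c|i|}$. Two centered phases of one sheet are at most $Cn_0$ steps apart. Their series $F$ differ by a unit whose constant term has modulus in $[\frac14,4]$.

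(b) Let $F_b$ be the series at $z_b$, and let the multiplicity $k_b\ge1$ be its order of vanishing in $x$. Then $\sum_bk_b\le C$. For $n$ large depending on $(\omega,E)$,
\begin{equation}\label{sep}
\|z_b+m\omega-z_c\|\ge\rho_n^{1/2}\qquad\text{if }|m|\le10n,\ (b,m)\ne(c,0).
\end{equation}

(c) In Lemma \ref{local}, suppose that $n\ge n_0$, $|\phi|\le1$ and $\Lambda\supset[-d,d]$. Then zeros of $F^\Lambda$ can be paired with centered eigenphases, both counted with multiplicity, so that all those in $D(x,\rho_n/8)$ are used. Paired points are within $e^{-cd}$ of each other, and so are the $2$-jets of $F^\Lambda$ and $F$ at them. In particular, $x$ is within $e^{-cd}$ of a centered eigenphase.
\end{lm}

If $E$ and $z_b$ are real, then $\partial_EF_b=\|\psi\|^2\ge1$. If $k_b=1$, we solve $F_b=0$ formally for the phase. This defines the speed $s_b$, its derivative $s_b'$, and the determinants $W_{abc}$ as in \eqref{W}.

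\subsection{Three rigidity lemmas}

These lemmas are the core of the paper.

\begin{lm}\label{remez}
For almost every $\omega$ and large $t$, the set of tame $E\in I$ having three simple sheets with $0<|W_{abc}|\le e^{-t}$ has measure at most $e^{-t^c}$.
\end{lm}

\begin{lm}\label{noline}
For almost every $\omega$ and almost every $E\in I$, we have $W_{abc}\ne0$ for any three real simple sheets whose speeds are distinct and not all of one sign.
\end{lm}

\begin{lm}\label{morse}
For almost every $\omega$ and every tame $E\in I$, each real sheet has $k_b\le2$.
\end{lm}

\section{Elimination of triple resonances}

Let $\ell$ be one of the scales $\ell_j$. Call three $\ell$-branches at one energy \emph{mixed} if their speeds are not all of one sign and differ pairwise by more than $e^{-S}$. For $t\le S$, let $X(\ell,t)$ be the set of $E\in I$ at which there is
\begin{itemize}
\item[(i)] a branch with $|\lambda_x|\le e^{-t}$, or
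\item[(ii)] a branch for which a first or second derivative of $z(E,\omega)$ exceeds $e^{4t}$ in modulus, or
\item[(iii)] a mixed triple with $|W|\le e^{-t}$.
\end{itemize}

\begin{prop}\label{X}
For almost every $\omega$ and $t_0(\omega)\le t\le S$, we have $\mes X(\ell,t)\le\ell^Ce^{-t^c}$. For large $N$, every real $E$ within $e^{-T}$ of $X(\ell,S)$ is $N$-nonresonant.
\end{prop}

\begin{proof}
The energies in (i) are images of $\ell^C$ intervals on which $|\lambda_x|\le e^{-t}$, so they have measure at most $\ell^Ce^{-t}$. By Lemma \ref{tame}, it remains to consider $E\in\cG(t^\theta)$ for which (i) fails.

Shifting the maximum of its eigenvector to $0$ turns any branch into an $\ell/3$-center. By Lemma \ref{sheets}(c), the branch agrees to second order with a simple sheet, up to $e^{-c\ell}$. That sheet is real, by symmetry under conjugation. The $2$-jet of $F$ is at most $e^{Ct^\theta}$ and $|F_x|\ge e^{-t}/2$, so (ii) fails. In case (iii) we obtain three real sheets with distinct speeds of both signs and $|W|\le2e^{-t}$. Lemmas \ref{noline} and \ref{remez} bound the measure of such $E$.

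For the last claim take $k=\lceil(\log N)^{2/\sigma}\rceil$. The energies in question lie in $\ell^C$ intervals, each shorter than $e^{-C_0k}$ if $A_0$ is large. Let $Y_\omega$ be the set of real differences of two phases for which $0$ is $k$-singular at one of these energies. By (S1), $\mes Y_\omega\le N^{-3}$. Now apply Lemma \ref{elim} with $m_1=N^\theta$ and $I_m=[0,1]$.
\end{proof}

\begin{prop}\label{triple}
For almost every $\omega$ and large $N$, the following is impossible. An energy $E\in I\setminus X(\ell,S)$ carries three $\ell$-branches, with speeds not all of one sign, such that
\[
\|z_i-x-m_i\omega\|\le e^{-T}\qquad(i=1,2,3)
\]
for some $x\in\T$ and integers $|m_i|\le4N$ at mutual distances at least $\ell^+$.
\end{prop}

\begin{proof}
By Lemma \ref{speeds} the triple is mixed. Put $u=z_2-z_1$, $w=z_3-z_1$ and $m=m_2-m_1$. Then $W=u_Ew_{EE}-w_Eu_{EE}$. Apply Lemma \ref{tang} with $\varepsilon=2e^{-T}$ and eliminate $E''$. This gives
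\begin{equation}\label{quad}
|u_EE'+u_\omega-m|+|WE'^2+W_1E'+W_2|\le e^{-T/4},
\end{equation}
where $W_1,W_2$ are quadratic in the first and second derivatives of $u,w$. We use this in two ways.

\emph{First, $m\omega$ lies in a small set.} Take $t=c\log\ell^+$ with $c$ small. If $E\notin X(\ell,t)$, then \eqref{quad} gives $|E'|\le e^{Ct}$. Hence $|m|\le e^{Ct}<\ell^+$, which is false. So $m\omega\in Y_\omega+\Z$, where $Y_\omega$ is the $2e^{-T}$-neighborhood of all differences of branch phases at energies in $X(\ell,t)$.

The set $X(\ell,t)$ consists of $\ell^C$ intervals of length at most $\ell^Ce^{-t^c}$. On each of them apply (S1) and (S2), with $k$ a small power of $t$. For $A_0$ large we get $\mes Y_\omega\le\beta$, where $\beta$ is smaller than any fixed power of $1/\ell$.

\emph{Second, few values of $m$ are available to each $\omega$.} Let $Q(\nu)$ be the quadratic expression in \eqref{quad} evaluated at $E'=(\nu-u_\omega)/u_E$. Its leading coefficient has modulus at least $e^{-CS}$, and $|Q(m)|\le e^{-T/5}$. For real $|\nu|\le10N$, let $Z_{\nu,\omega}$ be the set of values of $u$ over all mixed triples with energy outside $X(\ell,S)$ and $|Q(\nu)|\le e^{-T/5}$.

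Fix $\omega$. Since $u_E\ne0$, each value of $u$ comes from at most $\ell^C$ triples. So $\{(\nu,u):u\in Z_{\nu,\omega}\}$ has area at most $e^{-T/20}$. Let $I_m'$ be the set of $\omega$ for which $Z_{m,\omega}$ contains an interval of length $N^{-10}$. For fixed $\omega$, the real $\nu$ with this property form $\ell^C$ intervals of total length less than $1$. Therefore $\sum_m\mes I_m'\le\ell^C$.

If $\omega\notin I_m'$, then $m\omega$ is within $2N^{-10}$ of a boundary point of $Z_{m,\omega}$, modulo $1$. These boundary points lie on $\ell^C$ bounded $C^1$ graphs $y(\omega)$, on each of which either $|y'-m|\ge1$ or $|y'-m|\le1$. Graphs of the first kind account for a set of $\omega$ of measure at most $\ell^CN^{-9}$, which we discard for every $m$. Graphs of the second kind have domains of length at most $C/|m|$. Let $I_m$ be the union of these domains and $I_m'$.

Then $\omega\in I_m$, and $\sum_m\mes I_m\le\ell^C\log N$. By Lemma \ref{elim}, the remaining frequencies have measure at most $\ell^C(1/\ell^++\beta\log N)\le1/\ell$.
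\end{proof}

\section{The proofs of the lemmas}

\subsection{Proofs of Lemmas \ref{elim}--\ref{tang}}

\begin{proof}[Proof of Lemma \ref{elim}]
Modulo $1$, the point $m\omega$ is within $\beta$ of a boundary point of $Y_\omega$. Apart from finitely many $\omega$, these points lie on $B^C$ monotone $C^1$ graphs $y(\omega)$. We may assume that on each graph $|y'|\ge m_1/2$ throughout or $|y'|\le m_1/2$ throughout. In the first case the domain has length at most $C/m_1$. In the second, $m\omega-y(\omega)$ has derivative comparable to $m$. Within an interval $J$, it is then $\beta$-close to $\Z$ on a set of measure at most $C\beta(\mes J+1/|m|)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{tame}]
Let $k$ be a small power of $N^\theta$. Let $Y_{\omega,E}$ be the set of real differences of two phases for which $0$ is $k$-singular. By (S1) it has measure at most $\beta=e^{-ck^\sigma}$. Let $Y_\omega$ be the set of $u$ for which $\{E:u\in Y_{\omega,E}\}$ contains a disc, or a real interval, of radius $\beta^{1/4}$. By Fubini's theorem, $\mes Y_\omega\le C\beta^{1/2}$.

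Lemma \ref{elim} shows that $m\omega\notin Y_\omega+\Z$ for $N^\theta\le|m|\le10N$, outside a set of $\omega$ of measure $N^{-\theta/2}$. A semi-algebraic set containing no such disc or interval has area and length at most $k^C\beta^{1/4}$. Sum over $m$ and $N$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{speeds}]
The values of $u$ at points where $|u_E|\le N^{-3}$ form $\ell^C$ intervals of total length at most $\ell^CN^{-3}$. Apply Lemma \ref{elim} to their $N^{-3}$-neighborhood, with $m_1=\ell^{C_1}$. The exceptional measure is at most $1/\ell$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{tang}]
Fix the boxes, $m$, $m'$, and the integers $p,p'$ nearest to $u-m\omega$ and $w-m'\omega$. There are at most $N^5$ choices. Suppose the conclusion fails on a set of $\omega$ of measure at least $N^{-6}$. Choose a violating energy and violating phases as semi-algebraic functions of $\omega$. On some interval of length $N^{-C}$ they are $C^3$, with derivatives at most $N^C$. Here $C$ does not depend on $C_2$.

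On this interval, $g=u-m\omega-p$ satisfies $|g|\le\varepsilon$ and $|g'''|\le N^C$. Hence $|g'|+|g''|\le N^C\varepsilon^{1/3}$, and likewise for $w$. By the chain rule, the first two derivatives of $E(\omega)$ serve as $E'$ and $E''$. This is a contradiction.
\end{proof}

\subsection{Proofs of Lemmas \ref{local} and \ref{sheets}}

\begin{proof}[Proof of Lemma \ref{local}]
By (S2) the site $0$ is singular. So all sites with $n^\theta\le|i|\le10n$ are regular. Put $n'=\lceil n^{2\theta}\rceil$. Iterating \eqref{reg} gives $|\phi(n')|+|\phi(n'+1)|\le e^{-(\gamma-13\epsilon)n'}$.

The Wronskian of $\phi$ with the solution $i\mapsto f_{[1,i-1]}$ has modulus $1+o(1)$ on $[0,n']$. Hence $f_{[1,n']}$ or $f_{[1,n'-1]}$ has modulus at least $e^{(\gamma-14\epsilon)n'}$. By Cramer's rule, that interval serves in (S3) for the sites $1\le i\le n'/2$. Regular intervals serve for the other positive sites, and the left side is symmetric. All these bounds survive a perturbation of size $Cn\rho_n$. This proves the Green's function bound. The rest of (a) follows from the resolvent identity. So do the bounds $|F^\Lambda(x)|\le e^{-cd}$ and $\|\Psi^\Lambda\|_\infty\le\|\phi\|_\infty+\rho_n^{1/2}$, the latter on the whole polydisc.

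Let $k'=\lceil n^{4\theta/\sigma}\rceil$. By (L3), some phase within $\rho_n/10$ of $x$ has no $k'$-singular site in $\Lambda$. At that phase (S3) gives $|F^\Lambda|\ge e^{-\sqrt{d_n}}$. By Cartan's estimate, $|F^\Lambda|\ge e^{-C\sqrt{d_n}}$ on some circle about $x$ of radius between $\rho_n/2$ and $3\rho_n/4$.

By (a) and Rouch\'e's theorem, all admissible intervals give the same number of zeros inside this circle. Use the intervals $[1-j,n-j]$ with $n/3\le j\le2n/3$. Then $f_n$ has at least that many zeros in each of the disjoint discs $D(x-j\omega,\rho_n)$. So the number is bounded, by (S1). Consequently
\begin{equation}\label{prod}
|F^\Lambda(x')|\ge e^{-C\sqrt{d_n}}\prod_i|x'-x_i|\qquad\text{on }D(x,\rho_n/3),
\end{equation}
where $x_i$ are the zeros in $D(x,\rho_n/2)$. Together with Rouch\'e's theorem this gives (b).
\end{proof}

\begin{proof}[Proof of Lemma \ref{sheets}]
(a) A centered eigenphase is a $d$-center for every $d$. For $n\ge n_0$, passing from $[-n,n]$ to $[-2n,2n]$ changes $F$ and $\Psi$ by $e^{-cn}$ on a polydisc of radius $\rho_n$. Cauchy's estimates give convergence and the stated bounds. The decay of $\psi$ bounds the distance between centered phases. Moving the origin to $j$ multiplies $F$ by $G(0,0)/G(j,j)$, a unit with constant term $\psi(0)^2/\psi(j)^2$.

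(b) Suppose \eqref{sep} fails for a given pair of sheets. By (S2), both $0$ and $m$ are $k$-singular for $z_b$, for all large $k\le n^\theta$. Nonresonance at the scales between $n_0$ and $n$ forces $|m|\le n_0$. This is impossible for large $n$.

If $F_b$ vanishes to order at least $k$ in $x$, then \eqref{prod} and Taylor's formula give at least $k$ zeros of $F^\Lambda$ near $z_b$ at all large scales. For any finite family of sheets, the discs $D(z_b-j\omega,\rho_n)$ with $n/3\le j\le2n/3$ are eventually disjoint. Counting the zeros of $f_n$ in them gives $\sum k_b\le C$.

(c) Each zero of $F^{[-n,n]}$ near $x$ is a $cn$-center, with $\phi=\Psi^{[-n,n]}$. So Lemma \ref{local} applies to it at scale $2n$, and we iterate. The displacements of the zeros, the changes of their jets and the increments of $\|\Psi\|_\infty$ are all summable. The limits are centered eigenphases, and they lie in $|y|<h/2$ by (L4). Conversely, at a large scale exactly $k_b$ zeros lie next to a centered phase of the sheet $b$. They can be traced back through the scales in the same way.
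\end{proof}

\subsection{Proof of Lemma \ref{remez}}

Fix $\omega$ as in Lemma \ref{tame}. For a function $F(x,E)$ put
\[
\cJ F=\big(F_x^3,\ -F_x^2F_E,\ 2F_xF_EF_{xE}-F_x^2F_{EE}-F_E^2F_{xx}\big).
\]
At a zero of $F$ we have $\cJ(gF)=g^3\cJ F$. At a simple zero, $\cJ F=F_x^3\,(1,s,s')$.

For tame $E$, list the numbers $\Delta_{abc}=\det(\cJ F_a,\cJ F_b,\cJ F_c)$, each $k_ak_bk_c$ times. Let $r(E)$ be the number of zeros in this list, and $r_0$ its essential minimum over $U$. Let $\Phi(E)$ be the smaller of $1$ and the $(r_0+1)$-st smallest modulus in the list, with $\Phi=1$ if the list is too short. Then $\Phi>0$ on a set of positive area. Put
\[
h_t(E)=r_0t+\sum\max(\log|\Delta_{abc}|,-t).
\]
Always $h_t\ge C\max(\log\Phi,-t)$. On $\cG(t^\theta)$ we have $\log|\Delta_{abc}|\le Ct^\theta$. There $h_t\le Ct^\theta$ almost everywhere, and $h_t\le-t/2$ wherever $\Phi\le e^{-t}$.

\medskip\noindent\textbf{Step 1: $h_t$ is almost subharmonic.} Let $A$ be large, $R=A^{-C_3}$ and $t\ge A^{C}$, with $C_3$ and $C$ large. Let $D=D(E_1,10R)\Subset U$. We claim that there is a subharmonic function $\tilde h\le Ct$ on $D$ with
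\begin{equation}\label{subh}
|\tilde h-h_t|\le Ct/A\qquad\text{on }D\cap\cG(t^\theta).
\end{equation}

Take a power of two $n\asymp At$, and put $\chi(y)=nL(\omega,E_1;y)$. By (L1), $nL(\omega,E;y)=\chi(y)+O(t/A)$ on $D$. Also $n^{1-\sigma}\le t/A$. Summing over ordered triples of zeros of $f_n$ in $|y|<h$, define
\[
P(E)=\frac1{n^3}\sum\max\Big(\log\big|\det(\cJ f_n(x_i))_{i=1}^3\big|,\ 3\sum_{i=1}^3\chi(\Im x_i)-t\Big),
\qquad
P_0(E)=\frac1{n^3}\sum3\sum_{i=1}^3\chi(\Im x_i).
\]
No zero crosses $|y|=h$, and each summand of $P$ is plurisubharmonic. So $P$ is subharmonic. By (L2) and Cauchy's estimates, corresponding summands of $P$ and $P_0$ differ by $O(t)$.

Next, $P_0$ is almost constant. Let $p(y)=\int_\T\log|f_n(x+iy)|\,dx$. Jensen's formula gives
\[
2\pi\sum_{f_n(x)=0}\chi(\Im x)=\big[\chi p'-\chi'p\big]_{-h}^{h}+\int_{-h}^hp\,d\chi' .
\]
Here $p'(\pm h)$ does not depend on $E$, and $p=\chi+O(t/A)$ by (L2) and (L3). Hence $P_0=P_0(E_1)+O(t/A)$.

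Now let $E\in\cG(t^\theta)$. For a zero $x$ of $f_n$, let $j$ be a site where its Dirichlet eigenvector is largest. If $j$ is within $2d_n$ of an endpoint, then some site within $3d_n$ of that endpoint is $n^\theta$-singular. By (S1) there are at most $n^{1-\sigma/2}$ such zeros. For every other zero, $x+j\omega$ is a center. By Lemma \ref{sheets}(c), the zeros therefore correspond to the points $z_b-j\omega$ with $Ct\le j\le n-Ct$, each taken $k_b$ times, apart from $O(t+n^{1-\sigma/2})$ zeros.

At a matched zero, write $f_n=gF^\Lambda$. The $2$-jet of $F^\Lambda$ is within $e^{-2t}$ of its limit. The factor $g$ is a product of two determinants and has no zeros in a disc of radius $\rho_n$. By (L2), (L3) and Harnack's inequality, $\log|g|=\chi(\Im x)+O(t/A)$. This proves \eqref{subh} for $\tilde h=P-P_0(E_1)+r_0t$.

The sub-mean inequality and Lemma \ref{tame} now give $\tilde h\le Ct/A$ everywhere on $D(E_1,5R)$. Let $t\to\infty$ with $A$ fixed. It follows that $r(E)\ge r_0$ for \emph{every} tame $E$, including the real ones.

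\medskip\noindent\textbf{Step 2: smallness propagates.} Suppose $\Phi\le e^{-t}$ on a subset of $D(E_1,R)\cap\cG(t^\theta)$ of length or area at least $\rho$, and that $A\ge C\log(1/\rho)$. Seen from $D(E_1,2R)$, this subset has harmonic measure at least $c/\log(1/\rho)$ in $D(E_1,5R)$. The two-constants theorem for $\tilde h$ gives
\[
\Phi\le e^{-t/A}\qquad\text{on }D(E_1,2R)\cap\cG(t^\theta).
\]
We can repeat this with $t/A$, $R^2$ and $C\log A$ in place of $t$, $\rho$ and $A$. We do so until $A$ reaches a large constant. The product of the values of $A$ used is at most the square of the first. After that, boundedly many steps with moving centers cover any given compact subset of $U$.

Suppose now that $\mes\{E\in I:\Phi\le e^{-t}\}\ge e^{-t^c}$ for arbitrarily large $t$, with $c$ small. Starting from $A=Ct^c$, we find $\Phi\le e^{-\sqrt t}$ on any compact subset of $U$, outside a set whose area tends to $0$. So $\Phi=0$ almost everywhere, which is false.

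Finally, let $E\in I\cap\cG(t^\theta)$ and $0<|W_{abc}|\le e^{-t}$. Then $0<|\Delta_{abc}|\le e^{-t/2}$. Since $r(E)\ge r_0$, we get $\Phi(E)\le e^{-t/2}$. The lemma follows.\qed

\subsection{Preparation for Lemmas \ref{noline} and \ref{morse}}

Suppose one of these lemmas fails. By measurable selection and Lusin's theorem, there is a compact set $K\subset\R$ of positive measure, with a parameter $\xi\in K$, of one of two kinds.
\begin{itemize}
\item \emph{Case I.} Here $\xi=E$, and $\omega$ is a fixed frequency satisfying Lemmas \ref{speeds} and \ref{tang}. The sheets $1,2,3$ violate Lemma \ref{noline}.
\item \emph{Case II.} Here $\xi=\omega$, the energy $E(\omega)$ is continuous, and $k_1\ge3$.
\end{itemize}
In both cases $E\in\cG(n_0)$ for a fixed $n_0$. The real sheets $z_1(\xi),\dots,z_\nu(\xi)$ are continuous and have constant multiplicities. In Case I we may assume that each relation $W_{abc}=0$ or $s_b=s_c$ holds everywhere or nowhere on $K$. In Case II we may assume the same for each relation $z_b-z_1=\alpha\omega+\alpha'$ with $\alpha,\alpha'\in\Q$.

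Let $\xi_*$ be a density point of $K$, with frequency $\omega_*$ and energy $E_*$. Let $q\to\infty$ along the continued fraction denominators of $\omega_*$; we pass to subsequences freely. Put $M=Aq$, where $A$ is a large integer chosen last. Let $N\in[M,2M)$ be a power of two, and $\ell=\ell_*\asymp(\log q)^2$. Let $D$ be the disc about $\xi_*$ of radius $A_1/q$ in Case I and $A_1/q^2$ in Case II. Here $A_1$ is large and independent of $A$.

The unknowns $X=(z_1,\dots,z_\nu)$, together with $E$ in Case II, solve
\begin{equation}\label{sys}
\partial_x^{k_b-1}F_b=0\quad(1\le b\le\nu),\qquad\text{and in Case II also }F_1=0 .
\end{equation}
The Jacobian of this system at $\xi_*$ is invertible. By an \emph{identity} we mean a polynomial relation among $\xi$, $X$ and derivatives of the $F_b$ that holds on $K$.

We need one comparison. Let $\xi\in K$, $\Lambda\supset[-d,d]$ and $\|G_{\Lambda\setminus\{0\}}(z_b(\xi))\|\le B$. Pairing $\Psi_b$ with $\Psi^\Lambda$ expresses $F^\Lambda-F_b$ as two boundary terms. Hence
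\begin{equation}\label{jets}
|\partial^\alpha F^\Lambda-\partial^\alpha F_b|\le C_\alpha(B|\Lambda|)^{|\alpha|+1}e^{-cd}.
\end{equation}

\medskip\noindent\textbf{Step 1: continuation at scale $\ell$.} Let $F_b^n$ be $F^{[-n,n]}$ on the polydisc of radius $\rho_n/2$ about $(z_b(\xi_*),E_*,\omega_*)$. By Lemma \ref{local}(a) and telescoping, its derivatives are bounded uniformly in $n$. So \eqref{sys}, with $F_b^\ell$ in place of $F_b$, has a holomorphic solution $X^\ell$ on $8D$ with bounded derivatives.

Let $\xi\in K\cap8D$. If $X(\xi)$ lies in the polydiscs of scale $n$, then \eqref{jets} gives $|X(\xi)-X(\xi_*)|\le C(|\xi-\xi_*|+e^{-cn})$. For $n<\ell$ it then lies in the polydiscs of scale $2n$. Continuity starts this induction at a fixed scale. Thus $X(\xi)=X^\ell(\xi)+O(e^{-c\ell})$.

By the two-constants theorem, each identity holds for $X^\ell$ and $F_b^\ell$ on $4D$, up to $e^{-c\ell}$. In particular, let $a_b\ne0$ be the leading coefficient of $F_b$ in $x$ at $\xi_*$. Along $X^\ell$ we have
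\begin{equation}\label{taylor}
F_b^\ell(z_b^\ell+\zeta)=(a_b+o(1))\zeta^{k_b}+O(e^{-c\ell}),\qquad|\zeta|\le\rho_\ell/3 .
\end{equation}
In Case I, differentiate the identity $F_b=0$ in $E$. Since $\partial_EF_b\ge1$, this shows that every $k_b=1$.

\medskip\noindent\textbf{Step 2: crossings.} A \emph{crossing} $(b,c,m)$ is a solution $\xi\in8D$ of
\[
z_b^\ell(\xi)+m\omega-z_c^\ell(\xi)\in\Z,\qquad0<|m|\le M .
\]
The left side varies by $O(1/q)$ on $8D$. So only boundedly many $m$ can occur, with a bound depending on $A$. By \eqref{sep} they tend to infinity with $q$. The derivative of the left side is $s_b-s_c+o(1)$ in Case I and $m+O(1)$ in Case II.

Pairs with $s_b=s_c$ in Case I can be ignored. For them the left side is constant on $4D$ up to $e^{-c\ell}$, and it stays at least $N^{-3}/2$ away from $\Z$. This follows from Lemma \ref{speeds} if $|m|\ge\ell^{C_1}$, and from \eqref{sep} otherwise. To apply that lemma, note that for real $\xi$ the $z_b^\ell$ give $\ell$-branches, by Lemma \ref{local}(a) and eigenvalue interlacing.

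Thus there are boundedly many crossing points, and they are real. Put $\delta=\exp(-(\log q)^{3/2})$. Let $D^\circ$ be $4D$ with the discs of radius $\delta$ about these points removed. On $D^\circ$, all the above left sides are at least $c\delta$ away from $\Z$.

\medskip\noindent\textbf{Step 3: continuation at scale $M$.} Fix a sheet $b$. Call a site $|m|\le M$ \emph{marked} if $\|z_b+m\omega-z_c\|\le\rho_\ell/4$ at $\xi_*$ for some $c$. The sites $0$ and $\pm M$ are marked. Marked sites are singular at scale $\ell$, and by \eqref{sep} they are more than $10\ell$ apart.

Let $\Lambda$ be the interval strictly between two marked sites. Let $(x,E,\omega)$ be complex, with $|x-z_b(\xi_*)|+|E-E_*|+M|\omega-\omega_*|\le C/q$. Suppose $|F_c^\ell(x+m\omega)|\ge\delta^C$ at each marked $m\in\Lambda$. Then
\begin{equation}\label{green}
|G_\Lambda(i,j)|\le\delta^{-C'}e^{-c(|i-j|-3\ell)_+}.
\end{equation}
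To prove this we apply (S3) with the following intervals.
\begin{itemize}
\item Within $\ell/2$ of a marked site $m$, use $[m-\ell,m+\ell]$, or one half of it at an end of $\Lambda$. The bounds follow from Lemma \ref{local}(a) and the formula $G=G_{[-\ell,\ell]\setminus\{0\}}+\Psi\Psi^{\mathsf T}/F$.
\item At any other regular site, use \eqref{reg}.
\item At any other singular site $i$, use $[i-\ell,i+\ell]$. By nonresonance, $i$ is more than $10\ell$ away from the marked sites. At $\xi_*$ this box has $\|G\|\le e^{2d_\ell}$. Otherwise it would yield a $d_\ell$-center near $i$, and hence a marked site near $i$ by Lemma \ref{sheets}(c). The bound survives a perturbation of size $C/q$, and the regular sites give decay towards the ends of the box.
\end{itemize}

By \eqref{taylor}, the bound \eqref{green} applies to $[1,M-1]$ and $[1-M,-1]$ whenever $\xi\in D^\circ$ and the unknowns are within $\delta^C$ of $X^\ell(\xi)$. So $F_b^M:=F^{[1-M,M-1]}$ equals $F_b^\ell+O(e^{-c\ell})$ there. The system \eqref{sys} for the $F_b^M$ therefore has a holomorphic solution $X^M$ on $D^\circ$, with bounded jets. By \eqref{jets}, $X^M=X+O(e^{-cM})$ on $K\cap D^\circ$.

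Consider a point of $2D$ at distance at least $q^{-C}$ from the crossing points. From it, the removed discs have harmonic measure $o(1)$, while $K$ has harmonic measure bounded below. Hence
\begin{equation}\label{ident}
\text{at such points, each identity holds for $X^M$ and $F_b^M$ up to $e^{-cAq}$,}
\end{equation}
with $c$ independent of $A$.

\medskip\noindent\textbf{Step 4: the pole at a crossing.} Choose a crossing point $\xi_1\in D$ and put $w=\xi-\xi_1$. By pigeonhole there is a constant $\beta$, as large as we like, such that every crossing has $|w|\le q^{-3\beta}$ or $|w|\ge q^{-\beta}$. Call crossings of the first kind \emph{active}. Put $r=q^{-2\beta}$.

For a sheet $b$, let $m_-<0<m_+$ be the sites nearest to $0$ that occur in an active crossing $(b,c,m)$. Use $-M$ or $M$ if there is none on that side. We call these nearest crossings the \emph{bonds} of $b$. Put $F_b^0=F^{[m_-+1,m_+-1]}$. By \eqref{green}, the system \eqref{sys} for the $F_b^0$ has a solution $X^0$ that is holomorphic on the \emph{whole} disc $|w|\le q^{-\beta}/2$.

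The resolvent identity gives
\begin{equation}\label{schur}
F_b^M=F_b^0-R_{b,+}-R_{b,-},\qquad R_{b,+}=\tau^2\,G_{[1,M-1]}(m_+,m_+),\qquad\tau=1/f_{[1,m_+-1]} .
\end{equation}
The term $R_{b,-}$ is symmetric, and a missing bond contributes zero. For a bond $(b,c,m_+)$ we have $1/G_{[1,M-1]}(m_+,m_+)=F_c^\ell(x+m_+\omega)+O(e^{-c\ell})$.

Write $x=z_b^\ell+\zeta$. The function $\tau$ is a corner entry of a Green's function. It is holomorphic and zero-free for $|\zeta|,|w|\le q^{-\beta-2}$, and $|\log|\tau||\le CM$. So for $|\zeta|,|w|\le CMr$ it equals a real constant times $1+o(1)$. The same constant serves both ends of the bond. If $|m_+|\asymp q$, then $e^{-C|m_+|}\le|\tau|\le e^{-c|m_+|}$.

Using \eqref{taylor}, for $r/2\le|w|\le2r$ and $|\zeta|\le|\mu w|/2$ we obtain
\begin{equation}\label{pole}
R_{b,\pm}=\frac{(1+o(1))\,\tau^2}{a_c\,(\zeta+\mu w)^{k_c}},\qquad
\mu=\begin{cases}s_b-s_c&\text{in Case I},\\ m_\pm&\text{in Case II}.\end{cases}
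\end{equation}
Changes of size $e^{-c\ell}$ in the unknowns do not affect this formula.

\subsection{Proof of Lemma \ref{noline}}

We are in Case I, and all speeds are evaluated at $\xi_*$. Let $\cC$ be the set of real sheets $c$ with $W_{12c}=0$. Their points $(s_c,s_c')$ lie on one line. Let $\bar s$ be the mean speed over $\cC$.

Among the sheets $1,2,3$ there are $a,b$ with $s_as_b<0$ and $s_a+s_b\ne2\bar s$. Choose $m\in[q,2q]$ with $\|z_a+m\omega-z_b\|\le2/q$ at $\xi_*$. Let $\xi_1\in D$ be the corresponding crossing point.

Let $(c,c',m')$ be any active crossing. Apply Lemma \ref{tang} to it and to $(a,b,m)$, with $\varepsilon=N^{-3C_2-3}$. All derivatives are bounded, so $|E'|\asymp q$. We get
\[
\frac{m'}m=\frac{s_{c'}-s_c}{s_b-s_a}+o(1),\qquad(s_{c'}-s_c,\ s_{c'}'-s_c')\parallel(s_b-s_a,\ s_b'-s_a').
\]
Thus $|m'|\asymp q$, with constants independent of $A$, and $c\in\cC$ implies $c'\in\cC$. For large $A$, being joined by an active crossing is then a transitive relation. It splits $\cC$ into \emph{chains}. The speeds within a chain are distinct, and its bonds join the sheets that are consecutive in order of speed.

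For each bond in $\cC$ put
\[
j_{cc'}=\frac{\tau^2}{a_ca_{c'}(s_c-s_{c'})}=-j_{c'c}.
\]
Since $a_c=-\partial_EF_c/s_c$, this has the sign of $s_cs_{c'}/(s_c-s_{c'})$. Let $B=\max|j_{cc'}|$, so that $e^{-Cq}\le B\le e^{-cq}$. Along a subsequence, $B^{-1}j_{cc'}$ converges for every bond. Put $\alpha_c=\lim B^{-1}\sum_{c'}j_{cc'}$. The $\alpha_c$ sum to zero over each chain. They are not all zero, because the chains are paths.

By \eqref{schur} and \eqref{pole},
\[
z_c^M-z_c^0=B(\alpha_c+o(1))/w\qquad\text{for }r/2\le|w|\le2r .
\]
Insert this into the identity $W_{12c}=0$. By \eqref{ident}, its error is negligible if $A$ is large. The determinant formed from $X^0$ is holomorphic inside $|w|=r$. The remaining terms equal
\[
2Bw^{-3}\big(\det(1,s_i,\alpha_i)_{i=1,2,c}+o(1)\big).
\]
Multiply by $w^2$ and integrate over $|w|=r$. The last determinant must vanish. Hence $\alpha_c=\alpha(s_c-\bar s)$ on $\cC$, with $\alpha\ne0$.

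Every chain therefore has mean speed $\bar s$. So the chain containing $a$ and $b$ has at least three members. Order it by increasing speed. For consecutive members $c,c'$, the limit of $B^{-1}j_{cc'}$ is a proper partial sum of the numbers $\alpha(s_c-\bar s)$. These partial sums are nonzero and all have the same sign. Hence $s_cs_{c'}$ has the same sign on every bond of the chain.

But the speeds are monotone and take both signs. So $s_cs_{c'}$ is negative on exactly one of at least two bonds. This is a contradiction.\qed

\subsection{Proof of Lemma \ref{morse}}

We are in Case II; put $k=k_1\ge3$. Let $\cC$ be the set of real sheets with $z_b=z_1+\alpha_b\omega+\alpha_b'$ on $K$, for some $\alpha_b,\alpha_b'\in\Q$.

\emph{Choice of the crossing.} Let $p^-/q^-$ and $p/q$ be consecutive convergents of $\omega_*$. For $1\le j\le\nu^2+1$ put $p_j=jp+p^-$ and $q_j=jq+q^-$. Each $p_j/q_j$ lies in $D$ and is a crossing point of $(1,1,\pm q_j)$.

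We claim that for some $j$, no crossing between a sheet $b\in\cC$ and a sheet $c\notin\cC$ lies within $q^{-10}$ of $p_j/q_j$. Otherwise one pair $b,c$ occurs for two indices $j,j'$. Put $g=z_c^\ell-z_b^\ell$. For both indices, $q_jg(p_j/q_j)$ is within $q^{-7}$ of an integer. Write these two integers as $\alpha p_j+\alpha'q_j$, with $\alpha,\alpha'\in(j-j')^{-1}\Z$. Since $g'$ is bounded, $\alpha$ and $\alpha'$ are bounded, hence constant along a subsequence. In the limit, $z_c-z_b=\alpha\omega_*+\alpha'$ at $\xi_*$. This contradicts $c\notin\cC$.

Let $\xi_1=p_j/q_j$ for such a $j$. Up to $e^{-c\ell}$, crossings inside $\cC$ occur at rationals with denominator $O(M)$. So $(b,c,m)$ with $b\in\cC$ is active exactly when $c\in\cC$ and
\[
(m+\alpha_b-\alpha_c)\xi_1+\alpha_b'-\alpha_c'\in\Z .
\]
The active sites on the orbit of $z_1$ are thus periodic with period $q_j$, and their gaps are comparable to $q$. The sheets they carry, with their bonds, form a cycle, possibly a single loop. From now on we consider only this cycle.

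\emph{The polar parts.} For each bond define
\[
B_{b,\pm}(w)=\operatorname*{Res}_{\zeta=0}\frac{\tau^2}{a_ba_c\,\zeta^{k_b}(\zeta+m_\pm w)^{k_c}} .
\]
This is a nonzero multiple of $w^{1-k_b-k_c}$. The two ends of a bond give opposite values, since the two residues of this rational function sum to zero. Let $B$ be the largest modulus of these terms on $|w|=r$. Then $e^{-Cq}\le B\le e^{-cq}$, so the error in \eqref{ident} is negligible for large $A$.

All estimates below are on $|w|=r$. By \eqref{pole} and Cauchy's estimates,
\[
\partial_x^iR_{b,\pm}=O\big(B(qr)^{k_b-1-i}\big).
\]
Put $\delta z_b=z_b^M-z_b^0$ and $\delta E=E^M-E^0$. By the implicit function theorem these are $O(B)$. The identity $\partial_xF_1=0$ shows that $\partial_xF_1^0=O(B)$ at both solutions. The equation $F_1=0$ then gives $\delta E=O(B(qr)^2)$. The other equations in \eqref{sys} give
\begin{equation}\label{dz}
k_b\,\delta z_b=B_{b,+}+B_{b,-}+o(B).
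\end{equation}

Summing over the cycle yields $\sum k_b\delta z_b=o(B)$. By the identities defining $\cC$, each $\delta z_b-\delta z_1$ is holomorphic in the disc, up to a negligible error. So every negative Fourier coefficient of every $\delta z_b$ on the circle is $o(B)$. Now \eqref{dz} implies $B_{b,+}+B_{b,-}=o(B)$ for each $b$.

Going around the cycle, all bonds have modulus $(1+o(1))B$. In particular $B_{1,-}=-(1+o(1))B_{1,+}$. So the two neighbors of sheet $1$ have the same multiplicity $k'$.

\emph{The contradiction.} Use the identity $\partial_x^{k-2}F_1=0$. Since $\partial_x^{k-1}F_1^0$ vanishes at $X^0$, we have
\[
\partial_x^{k-2}(R_{1,+}+R_{1,-})=\partial_x^{k-2}F_1^0(X^0)+O(|\delta E|+B^2).
\]
The right side is a holomorphic function plus $o(Bqr)$. By \eqref{pole}, the left side equals
\[
-\frac{(k-1)!\,a_1}{k+k'-2}\,(m_+-m_-)\,w\,B_{1,+}(w)+o(Bqr).
\]
Since $m_-<0<m_+$, the main term has modulus comparable to $Bqr$. It is a multiple of a negative power of $w$. This is impossible.\qed

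\section{Sharp H\"older continuity}

Fix $\omega\in\Omega$ for which all the preceding statements hold. Let $\mu_N(x,E)$ be the minimum of $\|(H(x)-E)\phi\|$ over unit vectors $\phi$ supported in $[-N,N]$.

Let $\cF_N(\delta)$ be the compact set of $E\in I'$ with the following property. There are $x_0\in\T$, $r\in[e^{-5\sqrt N},e^{-\sqrt N}]$ and $\alpha,\beta\ge0$ with $\alpha+2\beta\le\delta$, such that
\begin{equation}\label{flat}
\mu_N(x_0+\zeta,E)\le\alpha\zeta^2+\beta r^2\qquad\text{for real }|\zeta|\le r .
\end{equation}
In this section $k=\lceil(\log N)^{2/\sigma}\rceil$. By (S1) and the Diophantine condition, for any real phase
\begin{equation}\label{few}
\#\{|i|\le4N:\ |f_{[i-k,i+k]}|\le e^{2k(\gamma-2\epsilon)}\}\le Ck .
\end{equation}

\subsection{From concentration to flatness}

\begin{prop}\label{start}
Let $K\ge1$ and $E\in I'$, and let $\eta$ be small depending on $K$. If $\cN(E+\eta)-\cN(E-\eta)\ge K\sqrt\eta$, then $E\in\cF_N(CK^{-2})$ for a power of two $N$ with $4\sqrt N\le\log(1/\eta)\le8\sqrt N$.
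\end{prop}

\begin{proof}
Put $\mathcal B=(H(x)-E)^2+\eta^2$. For every $i$ we have $K\sqrt\eta\le2\eta^2\int_\T\mathcal B^{-1}(i,i)\,dx$.

By \eqref{few}, each outer quarter of $[-N,N]$ contains $N/k^2$ consecutive regular sites. For $|i|\le N/2$, the $i$-th column of the resolvent at $E\pm\sqrt{-1}\,\eta$ is exponentially small in the middle of these stretches. Cut it off there. It follows that $\mathcal B^{-1}\delta_i$ has norm at most $\eta^{-4}e^{-N/k^3}$ outside $[-N,N]$.

Let $P$ be the restriction to $[-N,N]$. The variational formula for $\mathcal B^{-1}(i,i)$ gives $\mathcal B^{-1}(i,i)\le(P\mathcal BP)^{-1}(i,i)+1$. Let $\mu_{N,j}(x)^2$ be the ordered eigenvalues of $P(H-E)^2P$. Summing over $i$, we get
\[
cNK\sqrt\eta\le\sum_j\int_\T\frac{\eta^2}{\mu_{N,j}^2+\eta^2}\,dx .
\]
By dyadic decomposition, some $\eta'=2^l\eta$ with $l\ge0$ satisfies
\[
\sum_j\mes\{\mu_{N,j}<\eta'\}\ge cNK2^{3l/2}\sqrt\eta .
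\]
The left side is at most $2N+1$, so $\eta'\le C\eta^{2/3}$.

The function $\det(P(H(x)-E)^2P-\eta'^2)$ is holomorphic in a strip and bounded by $e^{CN}$. For most real $x$, all sites of $[-N,N]$ are regular, and then $\mu_N\ge2\eta'$. Also $\prod_j\mu_{N,j}\ge1$ by the Cauchy--Binet formula. So the determinant is at least $e^{-CN}$ at these $x$. By Jensen's formula it has at most $CN$ real zeros, counted with multiplicity.

Hence the sets $\{\mu_{N,j}<\eta'\}$ have at most $CN$ components in total. One of them contains an interval of radius $r=cK\sqrt{\eta'}$. On this interval $\mu_N\le\eta'=CK^{-2}r^2$.
\end{proof}

\subsection{Flatness passes to the previous scale}

\begin{prop}\label{descent}
Let $N$ be large, $\delta\le2$ and $E\in\cF_N(\delta)$. Then $E$ is $N$-nonresonant, and $E\in\cF_{N/2}(\delta+1/N)$.
\end{prop}

\begin{proof}
\emph{Choice of a scale.} Call a site $i$ \emph{bad} if $\|M_{[i-k,i+k]}(x_0)\|\le e^{2k(\gamma-4\epsilon)}$. At any other site, one of the four entries of this matrix gives an interval obeying \eqref{reg}. All sites within $ck$ of a bad site are counted in \eqref{few}. So the bad sites in $[-3N,3N]$ lie in boundedly many intervals of length $k$.

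If $j_{\max}$ is large, there is a long run of consecutive scales $\ell_j$ on which the bad sites form the same clusters. For each $\ell$ in the run, these clusters have diameter at most $\ell^{1/10}$ and mutual distances at least $2\ell^+$.

Take a box $\Lambda$ between $[-2N,2N]$ and $[-3N,3N]$, with ends far from the clusters. Take a box $\Lambda_i$ of radius slightly larger than $\ell$ about each cluster in $\Lambda$. Choose all endpoints to be endpoints of intervals obeying \eqref{reg}. Eigenvectors with energy within $e^{-C_0k}$ of $E$ then decay exponentially away from the clusters. So near $E$, the spectrum of $H_\Lambda(x_0)$ is the union of those of the $H_{\Lambda_i}(x_0)$, up to $e^{-c\ell}$.

Each $\Lambda_i$ has at most one eigenvalue within $4e^{-S}$ of $E$. Indeed, two such eigenvectors would have Wronskian $O(e^{-S})$ and would be concentrated on $C\ell^{1/10}$ sites. They would then be almost parallel, as in \cite{FSW}.

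The distance from $E$ to the spectrum of $H_{\Lambda_i}$ changes by at most $e^{-c\ell}$ at later scales of the run, as long as it is below $e^{-C_0k}$. So it lies in $[e^{-3T},4e^{-S}]$ for at most one scale. Choose $\ell$ for which this happens for no $i$. Call $\Lambda_i$ \emph{resonant} if it has an eigenvalue $\lambda_i$ within $e^{-3T}$ of $E$.

\emph{Nonresonance.} By Proposition \ref{X}, it suffices to show that $E$ is within $e^{-T}$ of $X(\ell,S)$. Suppose not. Then $|\lambda_i'|\ge e^{-S}/2$ for each resonant box. Moving its phase by less than $e^{-T}$ gives an $\ell$-branch at energy $E$. By Proposition \ref{triple}, either all $\lambda_i'$ have the same sign, or there are exactly two resonant boxes.

Let $\cS(\zeta)$ be the Schur complement of $H_\Lambda(x_0+\zeta)-E$ on the spectral subspace of $H_\Lambda(x_0)$ for $[E-e^{-2T},E+e^{-2T}]$. In a suitable orthonormal basis,
\[
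\cS(\zeta)=\cS_0+\zeta\cS_1+\zeta^2\cS_2+O(e^{3S}|\zeta|^3),
\]
\[
\|\cS_0\|\le e^{-2T},\qquad\cS_1=\operatorname{diag}(\lambda_i')+O(e^{-T}),\qquad\|\cS_2\|\le Ce^S .
\]
By \eqref{flat}, $\cS(\zeta)$ has an eigenvalue of size $O(r^2)$ for every $|\zeta|\le r$.

If $\cS_1$ is definite, each eigenvalue is monotone with slope at least $e^{-S}/4$ in modulus. It is then $O(r^2)$ only on a set of length $O(e^Sr^2)$. This is a contradiction.

If $\cS$ is a $2\times2$ matrix, then $|\det\cS(\zeta)|\le Cr^2e^{-2T}$ for $|\zeta|\le r$. The coefficient of $\zeta^2$ in the determinant is $\det\cS_1+O(e^{S-2T})$. So $|\det\cS_1|\le Ce^{S-2T}$, whereas $|\det\cS_1|\ge ce^{-2S}$. This is again a contradiction.

\emph{Descent.} Take the vector realizing $\mu_N(x_0,E)$ and shift its maximum to $0$. Then $x_0$ becomes a $\sqrt N$-center. By Lemma \ref{local}(a) and interlacing, $H_{[-3N,3N]}(x_0+\zeta)$ has a single eigenvalue $\lambda$ near $E$, and
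\begin{equation}\label{a012}
\lambda(x_0+\zeta)-E=c_0+c_1\zeta+c_2\zeta^2+O(e^{N^{3\theta}}|\zeta|^3).
\end{equation}
Evaluating \eqref{flat} at $\zeta=0,\pm r$ gives
\[
|c_0|\le r^2,\qquad|c_1|\le3r,\qquad|c_2|\le\delta+o(1/N).
\]
The eigenvector is $O(e^{-cN})$ outside $[-N/3,N/3]$. Put $r'=e^{-\sqrt{N/2}}$. For $|\zeta|\le r'$ we then have $\mu_{N/2}(x_0+\zeta,E)\le\delta\zeta^2+r'^2/(2N)$, as required.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Suppose $\cN$ is not $\frac12$-H\"older on $I'$. Then the hypothesis of Proposition \ref{start} holds for every $K$, with arbitrarily small $\eta$. By Proposition \ref{descent}, the compact sets $\cF_n(2/n)$ are nonempty and nested for all large powers of two $n$. Let $E$ belong to all of them. The same proposition shows that $E$ is tame.

At each scale $n$ we have a real $\sqrt n$-center satisfying \eqref{a012}, and $c_1,c_2\to0$ as $n\to\infty$. By Lemma \ref{sheets}, a subsequence of these centers converges to one of finitely many centered eigenphases, and the $2$-jets of $F^\Lambda$ converge too. The eigenvalue $\lambda$ solves $F^\Lambda(x,\lambda(x))=0$. So the limit is a real sheet with $F_x=F_{xx}=0$. This contradicts Lemma \ref{morse}.

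Thus $\cN$ is locally $\frac12$-H\"older on the open set $\{L>0\}$. By the Thouless formula, $L$ is locally a Hilbert transform of $\cN$ plus a smooth function. Privalov's theorem gives the same regularity for $L$; see \cite[\S10]{GS1}.\qed

\subsection{Proof of Corollary \ref{cor}}

For $\lambda>\lambda_0(f)$ the Lyapunov exponent is positive at all energies \cite{SS}, which gives (a). A non-critical energy either has $L>0$ or is subcritical. Near subcritical energies, $\frac12$-H\"older continuity holds for Diophantine $\omega$ by \cite{A2,AJ2}. This gives (b).\qed

\appendix
\section{Proof of Remark \ref{opt}}

Let $E_+$ be the top of the spectrum, and $q$ a continued fraction denominator of $\omega$. By the IMS localization formula, there are $x_0$ and a unit vector $\phi$ supported in $[1,q]$ such that $g(x)=E_+-\langle\phi,H(x)\phi\rangle$ satisfies $g(x_0)\le Cq^{-2}$. Since $g\ge0$ and $|g''|\le C$, we have $g\le Cq^{-2}$ for $|x-x_0|\le2/q$.

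Every orbit enters this interval within $q$ steps. So each block of $3q$ sites carries such a trial vector in its interior. The min-max principle gives $\cN(E_+)-\cN(E_+-Cq^{-2})\ge1/(3q)$.\qed

\begin{thebibliography}{HSY}
\bibitem[A1]{A1} A. Avila, Global theory of one-frequency Schr\"odinger operators, Acta Math. 215 (2015).
\bibitem[A2]{A2} A. Avila, KAM, Lyapunov exponents and the spectral dichotomy for typical one-frequency Schr\"odinger operators, preprint (2023).
\bibitem[AJ1]{AJ1} A. Avila, S. Jitomirskaya, Almost localization and almost reducibility, J. Eur. Math. Soc. 12 (2010).
\bibitem[AJ2]{AJ2} A. Avila, S. Jitomirskaya, H\"older continuity of absolutely continuous spectral measures for one-frequency Schr\"odinger operators, Comm. Math. Phys. 301 (2011).
\bibitem[B1]{B1} J. Bourgain, H\"older regularity of integrated density of states for the almost Mathieu operator in a perturbative regime, Lett. Math. Phys. 51 (2000).
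\bibitem[B2]{B2} J. Bourgain, Green's function estimates for lattice Schr\"odinger operators and applications, Ann. of Math. Studies 158 (2005).
\bibitem[BG]{BG} J. Bourgain, M. Goldstein, On nonperturbative localization with quasi-periodic potential, Ann. of Math. 152 (2000).
\bibitem[BJ]{BJ} J. Bourgain, S. Jitomirskaya, Continuity of the Lyapunov exponent for quasiperiodic operators with analytic potential, J. Stat. Phys. 108 (2002).
\bibitem[CSZ]{CSZ} H. Cao, Y. Shi, Z. Zhang, Anderson localization and H\"older continuity of the integrated density of states for analytic quasiperiodic Schr\"odinger operators, arXiv:2603.07180.
\bibitem[FSW]{FSW} J. Fr\"ohlich, T. Spencer, P. Wittwer, Localization for a class of one dimensional quasi-periodic Schr\"odinger operators, Comm. Math. Phys. 132 (1990).
\bibitem[GJ]{GJ} L. Ge, S. Jitomirskaya, Hidden subcriticality, symplectic structure, and universality of sharp arithmetic spectral results for type I operators, preprint.
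\bibitem[GYZ]{GYZ} L. Ge, J. You, X. Zhao, H\"older regularity of the integrated density of states for quasi-periodic long-range operators on $\ell^2(\Z^d)$, Comm. Math. Phys. 392 (2022).
\bibitem[GS1]{GS1} M. Goldstein, W. Schlag, H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions, Ann. of Math. 154 (2001).
\bibitem[GS2]{GS2} M. Goldstein, W. Schlag, Fine properties of the integrated density of states and a quantitative separation property of the Dirichlet eigenvalues, Geom. Funct. Anal. 18 (2008).
\bibitem[GS3]{GS3} M. Goldstein, W. Schlag, On resonances and the formation of gaps in the spectrum of quasi-periodic Schr\"odinger equations, Ann. of Math. 173 (2011).
\bibitem[HS1]{HS1} R. Han, W. Schlag, Avila's acceleration via zeros of determinants, and applications to Schr\"odinger cocycles, arXiv:2212.05988.
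\bibitem[HS2]{HS2} R. Han, W. Schlag, H\"older continuity of the integrated density of states for quasi-periodic Jacobi block matrices, arXiv:2511.07607.
\bibitem[HSY]{HSY} R. Han, W. Schlag, F. Yang, Cantor spectrum at a fixed Diophantine frequency, arXiv:2611.31904.
\bibitem[HZ]{HZ} R. Han, S. Zhang, Large deviation estimates and H\"older regularity of the Lyapunov exponents for quasi-periodic Schr\"odinger cocycles, arXiv:1803.02035.
\bibitem[JKS]{JKS} S. Jitomirskaya, D. Koslover, M. Schulteis, Continuity of the Lyapunov exponent for analytic quasiperiodic cocycles, Ergodic Theory Dynam. Systems 29 (2009).
\bibitem[SS]{SS} E. Sorets, T. Spencer, Positive Lyapunov exponents for Schr\"odinger operators with quasi-periodic potentials, Comm. Math. Phys. 142 (1991).
\bibitem[YY]{YY} J. Ye, J. You, Sharpness of the acceleration-dependent H\"older exponent for the integrated density of states, arXiv:2611.15014.
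\bibitem[Y]{Y} J. You, Quantitative almost reducibility and its applications, Proc. ICM 2018.
\end{thebibliography}
\end{document}
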